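\documentclass[oneside]{amsart}
\usepackage[top=2.5cm,bottom=3.5cm,left=2.2cm,right=2.2cm]{geometry}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\gS}{g_{\mathbb S^n}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Eigenvalues of the critical GJMS operator]{Sharp upper bounds for all eigenvalues\\ of the critical GJMS operator on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_n^g$ be the conformally covariant operator of order $n$ of a metric $g$ in the standard conformal class of $\Sn$, $n\ge2$. We prove that its $k$-th positive eigenvalue satisfies
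\[
\lambda_k(P_n^g)\,\vol(g)\le k\,n!\,|\Sn|
\]
for every $k\ge1$. The constant is optimal for every $k$, and equality holds only for $k=1$ and round metrics. This solves the problem of maximizing the eigenvalues of the Paneitz operator on $\mathbb S^4$, and of its analogue in every dimension, among conformal metrics of fixed volume. For $n=2$ we obtain a short proof of Nadirashvili's conjecture, first proved by Karpukhin, Nadirashvili, Penskoi and Polterovich.
\end{abstract}

\subjclass[2020]{Primary 58J50; Secondary 35P15, 53C18, 35J30.}
\keywords{GJMS operator, Paneitz operator, $Q$-curvature, conformal spectrum, Hersch's inequality, negative eigenvalues.}

\maketitle

\section{Introduction}

Let $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of the Laplacian of a metric $g$ on $\mathbb S^2$. The classical inequality of Hersch \cite{Her} is the case $k=1$ of
\begin{equation}\label{eq:knpp}
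\lambda_k(-\Delta_g)\,\vol(g)\le 8\pi k .
\end{equation}
Korevaar \cite{Kor} proved a bound that is linear in $k$, and metrics close to a union of $k$ equal spheres show that $8\pi k$ cannot be lowered \cite{CE}. Nadirashvili \cite{Nad} conjectured \eqref{eq:knpp} for all $k$. After the cases $k=2$ \cite{Nad,Pet} and $k=3$ \cite{NS}, the conjecture was proved by Karpukhin--Nadirashvili--Penskoi--Polterovich \cite{KNPP}.

In dimension $n$, the role of the Laplacian of a surface is played by the critical GJMS operator \cite{GJMS}, which governs the conformal change of the $Q$-curvature. On the round sphere it is the operator $P_n$ that acts on spherical harmonics of degree $\ell$ as multiplication by
\[
p_\ell\coloneqq\ell(\ell+1)\cdots(\ell+n-1),
\]
and for $g=e^{2w}\gS$ one has $P_n^g=e^{-nw}P_n$. It is the Paneitz operator for $n=4$, and it is nonlocal for odd $n$. The form $\int_{\Sn}uP_nu\,dv$ is invariant under the M\"obius group $\operatorname{Conf}(\Sn)$, and stereographic projection turns it into $\int_{\R^n}|(-\Delta)^{n/4}u|^2\,dy$. We refer to \cite{Bec,Bra} for these facts.

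The eigenvalues $0=\lambda_0(P_n^g)<\lambda_1(P_n^g)\le\dots$ scale like the inverse of the volume, and one is led to ask for the analogue of \eqref{eq:knpp}. The maximization problem for the Paneitz operator on four-manifolds was taken up by P\'erez-Ayala \cite{PA}. Hersch's argument carries over to $P_n$ and settles the case $k=1$; for low eigenvalues in even dimensions, see the recent paper of Kim \cite{Kim}. Extremal eigenvalues of GJMS operators of order below $n$ are studied in \cite{HPP}. To our knowledge, no sharp bound was known for any $k\ge3$ in any dimension $n\ge3$. The proof in \cite{KNPP} combines the existence theory for maximal metrics with Ejiri's index estimate for harmonic two-spheres \cite{Ej}. That estimate rests on complex geometry and has no known counterpart in higher dimensions.

Our first result solves the problem for all $k$ and $n$.

\begin{thm}\label{thm:sphere}
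Let $n\ge2$ and $k\ge1$. Every smooth metric $g$ conformal to $\gS$ satisfies
\begin{equation}\label{eq:main}
\lambda_k(P_n^g)\,\vol(g)\le k\,n!\,|\Sn| ,
\end{equation}
and the right side is the supremum of the left side over all such $g$. Equality holds if and only if $k=1$ and $g=c\,\Psi^*\gS$ with $c>0$ and $\Psi\in\operatorname{Conf}(\Sn)$.
\end{thm}

The right side of \eqref{eq:main} is $nk$ times the total $Q$-curvature. For the Paneitz operator on $\mathbb S^4$ it equals $64\pi^2k$.

The proof does not use the positivity of the volume density, and it gives a sharp inequality on $\R^n$ with no sign condition. For a real function $V\in L^1(\R^n)$, let $N(V)$ be the supremum of the dimensions of the subspaces of $C_c^\infty(\R^n)$ on which
\[
\int_{\R^n}\bigl(|(-\Delta)^{n/4}u|^2-Vu^2\bigr)\,dy
\]
is negative definite. For bounded $V$ that vanish at infinity, this is the number of negative eigenvalues of $(-\Delta)^{n/2}-V$.

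\begin{thm}\label{thm:flat}
Let $n\ge2$. Every real $V\in L^1(\R^n)$ satisfies
\[
N(V)\ge\frac1{n!\,|\Sn|}\int_{\R^n}V\,dy .
\]
For each $k\ge1$, the supremum of $\int_{\R^n}V\,dy$ under the condition $N(V)\le k$ is $k\,n!\,|\Sn|$.
\end{thm}

In dimension two, lower bounds of this kind go back to \cite{GNY,GNS}.

Our method also gives new information on surfaces. Let $M$ be a closed connected surface and $\iota:M\to\Sn$ an immersion with mean curvature vector $H$ in $\Sn$. Its Willmore energy is $\mathcal W(\iota)\coloneqq\int_M(1+|H|^2)\,dv_{\iota^*\gS}$.

\begin{thm}\label{thm:willmore}
For every metric $g$ on $M$ conformal to $\iota^*\gS$ and every $k\ge1$,
\[
\lambda_k(-\Delta_g)\,\vol(g)\le 2k\,\mathcal W(\iota).
\]
\end{thm}

For the identity map of $\mathbb S^2$ this is \eqref{eq:knpp}, so the factor $2k$ is optimal. The conformal volume bounds of Li--Yau \cite{LY} and Eddaoudi--Girouard \cite{EG} give the cases $k=1$ and $k=2$. That of Kokarev \cite{Kok} gives all $k$, with a non-sharp constant that depends on $n$.

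The proofs have two parts. Hersch used as test functions the components of a M\"obius transformation, chosen to be orthogonal to the constants. In Section~\ref{sec:maps} we replace the parameters of this transformation by $k\times k$ matrices, which need not commute. This produces maps from $\Sn$ into a larger sphere, and Brouwer's theorem shows that one of them is orthogonal to $k$ given functions. The formula for these maps is a real version of the realization formula for multipliers of the Drury--Arveson space \cite{AM,BTV}. They play the role that Blaschke products have in the work of Fisher--Micchelli \cite{FM} on the disc.

In Section~\ref{sec:energy} we show that these maps have at most $k$ times the energy of a M\"obius transformation. The argument resembles one in the work of Frank--Ge--Wang--Wei on the sharp inequality between the total $Q$-curvature and the total scalar curvature. To compare covariant expressions of orders four and two, they correct two factors by a common term, with its coefficient chosen so that both remainders are perfect squares \cite[Section~4]{FGWW}. We make a similar correction for the orders $n$ and $n-2$. One corrected form controls the symmetric part of our matrices, and the other controls the skew-symmetric part. We use none of the theorems of \cite{FGWW}.

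Theorems~\ref{thm:sphere} and~\ref{thm:flat} are deduced in Section~\ref{sec:proofs}. Section~\ref{sec:two} gives a local version of the energy estimate on surfaces and proves Theorem~\ref{thm:willmore}. It depends only on Section~\ref{sec:maps}.

\section{Existence of test maps}\label{sec:maps}

In this section we construct the test maps. All functions and matrices are real, and $|\cdot|$ is the Euclidean or Frobenius norm. We regard $\Sn$ as the unit sphere of $\R^{n+1}$, and sums over $i$ run from $1$ to $n+1$.

Let $\cK_k$ be the set of matrices of size $(1+(n+1)k)\times k$ with operator norm at most one. It is compact and convex. We split $U\in\cK_k$ into a row $c$ and $k\times k$ blocks $A_i$, so that
\begin{equation}\label{eq:contraction}
U=\begin{pmatrix}c\\A_1\\ \vdots\\A_{n+1}\end{pmatrix},
\qquad
U^TU=c^Tc+\sum_iA_i^TA_i\le I .
\end{equation}
For $|x|\le1$ we put
\[
D_U(x)\coloneqq I-\sum_ix_iA_i,
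\qquad
\Phi_U(x)\coloneqq c\,D_U(x)^{-1}.
\]
The row vector $\Phi_U(x)$ is defined wherever $D_U(x)$ is invertible. This is the case for $|x|<1$, because $\sum_ix_iA_i$ has operator norm at most $|x|$ by \eqref{eq:contraction} and the Cauchy--Schwarz inequality. We call $U$ \emph{regular} if $D_U(x)$ is invertible for all $x\in\Sn$ as well. By convention, $\cK_0$ consists of one regular element, for which $\Phi_U=0$.

\begin{thm}\label{thm:maps}
Let $\nu_1,\dots,\nu_k$ be finite signed Borel measures on $\Sn$ without atoms. Then there are a smooth map $\Theta:\Sn\to\R^{1+(n+1)k}$, an integer $0\le m\le k$ and a regular $U\in\cK_m$ such that
\begin{equation}\label{eq:orth}
\int_{\Sn}\Theta\,d\nu_j=0\qquad\text{for }j=1,\dots,k
\end{equation}
and
\begin{equation}\label{eq:kernel}
\Theta(x)\cdot\Theta(y)=1-(1-x\cdot y)\,\Phi_U(x)\cdot\Phi_U(y)\qquad\text{for all }x,y\in\Sn .
\end{equation}
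In particular, $|\Theta|=1$ on $\Sn$.
\end{thm}

\begin{proof}
\emph{Step 1: the maps.}
For $U\in\cK_k$ define the row vectors
\[
\Xi_U(x)\coloneqq\bigl(1,\,x_1\Phi_U(x),\dots,x_{n+1}\Phi_U(x)\bigr),
\qquad
\Theta_U(x)\coloneqq\Xi_U(x)\,(I-UU^T)^{1/2}.
\]
The equation $\Phi_UD_U=c$ says that $\Xi_UU=c+\sum_ix_i\Phi_UA_i=\Phi_U$. Hence, at all points of the closed unit ball where $D_U$ is invertible,
\begin{equation}\label{eq:kernelball}
\Theta_U(x)\cdot\Theta_U(y)
=\Xi_U(x)\cdot\Xi_U(y)-\Phi_U(x)\cdot\Phi_U(y)
=1-(1-x\cdot y)\,\Phi_U(x)\cdot\Phi_U(y).
\end{equation}
In particular, $|\Theta_U|\le1$ at these points.

\medskip
\noindent\emph{Step 2: a fixed point.}
Fix $0<r<1$. Let $M(U)$ be the matrix, of the same size as $U$, whose $j$-th column is
\[
\int_{\Sn}\Xi_U(rx)^T\,d\nu_j(x).
\]
It depends continuously on $U\in\cK_k$. We now use the argument of Hartman--Stampacchia \cite{HS}. Let $\Pi$ be the nearest point projection onto $\cK_k$ in the Frobenius norm. By Brouwer's theorem, the map $U\mapsto\Pi(U+M(U))$ has a fixed point $U_r\in\cK_k$. With $M\coloneqq M(U_r)$, the characterization of the nearest point gives
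\begin{equation}\label{eq:vi}
\tr(M^TU')\le\tr(M^TU_r)\qquad\text{for all }U'\in\cK_k .
\end{equation}

Write $M=\sum_as_au_av_a^T$ with $s_a>0$ and orthonormal systems $(u_a)$ and $(v_a)$. The choice $U'=\sum_au_av_a^T$ in \eqref{eq:vi} yields $\sum_as_a\le\sum_as_a\,u_a^TU_rv_a$. Since $U_r$ has norm at most one, we must have $u_a^TU_rv_a=1$ for each $a$. Therefore $U_rv_a=u_a$ and $U_r^Tu_a=v_a$. It follows that $I-U_rU_r^T$, and hence its square root, annihilates the columns of $M$. This means that
\begin{equation}\label{eq:orthr}
\int_{\Sn}\Theta_{U_r}(rx)\,d\nu_j(x)=0\qquad\text{for }j=1,\dots,k .
\end{equation}

\medskip
\noindent\emph{Step 3: the limit $r\to1$.}
Along a sequence $r\to1$ we have $U_r\to U\in\cK_k$. Let $\Sigma$ be the set of $x\in\Sn$ at which $D_U(x)$ is singular. If $x\in\Sigma$ and $D_U(x)v=0$ with $|v|=1$, then $\sum_ix_i\,v\cdot A_iv=1$, and so
\[
|cv|^2+\sum_i|A_iv-x_iv|^2=|Uv|^2-2+1\le0 .
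\]
Thus
\begin{equation}\label{eq:joint}
cv=0,\qquad A_iv=x_iv\quad\text{for all }i .
\end{equation}
Each $x_i$ is an eigenvalue of $A_i$, so $\Sigma$ is finite. For $x\in\Sn\setminus\Sigma$ we have $\Theta_{U_r}(rx)\to\Theta_U(x)$. These functions are bounded by one and the measures have no atoms. By \eqref{eq:orthr} and dominated convergence, $\Theta\coloneqq\Theta_U$ satisfies \eqref{eq:orth}.

\medskip
\noindent\emph{Step 4: removal of the singularities.}
Suppose that $U$ is not regular, and take $v$ as in \eqref{eq:joint}. Let $O$ be an orthogonal matrix whose last column is $v$. Then
\[
cO=(c',0),\qquad O^TA_iO=\begin{pmatrix}A_i'&0\\ *&*\end{pmatrix},
\]
where $c'$ and $A_i'$ have $k-1$ columns. The blocks $cO$ and $O^TA_iO$ again satisfy \eqref{eq:contraction}. Passing to a submatrix does not increase the operator norm, so $c'$ and the $A_i'$ form an element $U'\in\cK_{k-1}$. The triangular form shows that $\Phi_UO=(\Phi_{U'},0)$ on $\Sn\setminus\Sigma$.

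After at most $k$ such steps we reach a regular $U''\in\cK_m$ and an orthogonal matrix $O''$ with $\Phi_UO''=(\Phi_{U''},0)$ on $\Sn\setminus\Sigma$. Hence $\Phi_U$, and with it $\Theta$, extends smoothly to $\Sn$. By \eqref{eq:kernelball} and continuity, \eqref{eq:kernel} holds with $U''$ in place of $U$.
\end{proof}

\section{The energy of the test maps}\label{sec:energy}

In this section we bound the energy of the maps of Theorem~\ref{thm:maps} and determine when the bound is attained. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the inner product and the norm of $L^2(\Sn,dv)$, where $dv$ is the round measure. Operators act on vector and matrix functions entry by entry, and inner products are summed over the entries.

\begin{thm}\label{thm:energy}
Let $m\ge0$, let $U\in\cK_m$ be regular, and let $\Theta$ be a smooth map satisfying \eqref{eq:kernel}. Then
\[
\la\Theta,P_n\Theta\ra\le m\,n!\,|\Sn| .
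\]
If $m\ge1$ and equality holds, then $m=1$ and $\Theta(x)\cdot\Theta(y)=\Psi(x)\cdot\Psi(y)$ for some $\Psi\in\operatorname{Conf}(\Sn)$.
\end{thm}

We begin with some facts on the spaces $\cH_\ell$ of spherical harmonics of degree $\ell$. The covariant operator $P_{n-2}$ of order $n-2$ acts on $\cH_\ell$ as multiplication by
\[
q_\ell\coloneqq\frac{(\ell+n-2)!}{\ell!}>0 .
\]
We also put $r_\ell\coloneqq(\ell+n-3)!/(\ell+1)!$, with the convention $r_0\coloneqq1$ if $n=2$. For $\ell\ge1$,
\begin{equation}\label{eq:qr}
q_{\ell-1}=\ell(\ell+1)r_\ell,\qquad
q_\ell=(\ell+1)(\ell+n-2)r_\ell,\qquad
q_{\ell+1}=(\ell+n-2)(\ell+n-1)r_\ell .
\end{equation}

Let $h\in\cH_\ell$, extended to $\R^{n+1}$ as a homogeneous harmonic polynomial. Then $x_ih=h_i^++h_i^-$ with $h_i^\pm\in\cH_{\ell\pm1}$ and $h_i^-=\partial_ih/(2\ell+n-1)$. Euler's identity gives
\begin{equation}\label{eq:pm}
\sum_i\|h_i^-\|^2=\frac{\ell}{2\ell+n-1}\|h\|^2,
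\qquad
\sum_i\|h_i^+\|^2=\frac{\ell+n-1}{2\ell+n-1}\|h\|^2 .
\end{equation}
The gradient of $h$ on the sphere has the components
\begin{equation}\label{eq:grad}
(\nabla h)_i=\partial_ih-\ell x_ih=-\ell\,h_i^++(\ell+n-1)\,h_i^- .
\end{equation}

The following commutator identity is known; see \cite{Case} for identities of this type.

\begin{lem}\label{lem:comm}
We have $\sum_ix_iP_nx_i=P_n+n(n-1)P_{n-2}$.
\end{lem}

\begin{proof}
The operator $\sum_ix_iP_nx_i-P_n$ commutes with rotations, so it acts as a scalar on each $\cH_\ell$. We have
\begin{equation}\label{eq:pdiff}
p_{\ell+1}-p_\ell=n(\ell+n-1)q_\ell,\qquad p_\ell-p_{\ell-1}=n\ell q_\ell .
\end{equation}
By \eqref{eq:pm}, the scalar is $nq_\ell\bigl((\ell+n-1)^2-\ell^2\bigr)/(2\ell+n-1)=n(n-1)q_\ell$.
\end{proof}

For a smooth function $F$ on $\Sn\times\Sn$, let $\Lambda[F]$ be obtained by applying $P_n$ in the second variable and integrating over the diagonal. Thus $\Lambda$ is linear and
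\[
\Lambda[u(x)v(y)]=\la u,P_nv\ra .
\]
For smooth $z,z':\Sn\to\R^{n+1}$ we write $z_0\coloneqq x\cdot z$ and define two symmetric bilinear forms,
\begin{align*}
\cE(z,z')&\coloneqq\la z,P_{n-2}z'\ra-\la z_0,P_{n-2}z_0'\ra,\\
\cB(z,z')&\coloneqq\frac1{n(n-1)}\,\Lambda\Bigl[\bigl((x-y)\cdot z(x)\bigr)\bigl((y-x)\cdot z'(y)\bigr)\Bigr].
\end{align*}
We abbreviate $\cE(z)=\cE(z,z)$, and similarly for other forms. The form $\cE$ will appear in the energy of $\Theta$, and $\cB$ is the correction. The two corrected forms are
\[
\cT_\pm\coloneqq\cE\pm\cB .
\]

By the Hodge decomposition, every $z$ can be written as
\[
z=z_0\,x+\nabla f+\beta ,
\]
where $\beta=\beta(z)$ is tangent to $\Sn$ and divergence free. We put
\[
\varphi(z)\coloneqq(n-2)z_0+\Delta f .
\]
A superscript $(\ell)$ will denote the projection onto $\cH_\ell$, taken entry by entry.

\begin{lem}\label{lem:squares}
For every smooth $z$,
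\begin{align}
\cT_-(z)&=\frac{n-2}{n-1}\,\la\beta,P_{n-2}\beta\ra,\label{eq:Tminus}\\
\cT_+(z)&=\frac{n}{n-1}\,\la\beta,P_{n-2}\beta\ra+2\sum_{\ell\ge0}r_\ell\,\|\varphi(z)^{(\ell)}\|^2 .\label{eq:Tplus}
\end{align}
In particular, both forms are nonnegative.
\end{lem}

\begin{proof}
Expanding the definition of $\cB$, with $i,j$ running from $1$ to $n+1$, we find
\begin{equation}\label{eq:Bexp}
n(n-1)\cB(z)=\la z_0,P_nz_0\ra-2\sum_i\la x_iz_0,P_nz_i\ra+\sum_{i,j}\la x_jz_i,P_n(x_iz_j)\ra .
\end{equation}
Let $z^\top\coloneqq z-z_0x$ and $w_{ij}\coloneqq x_iz_j-x_jz_i$. Lemma~\ref{lem:comm} gives
\begin{align*}
\frac12\sum_{i,j}\la w_{ij},P_nw_{ij}\ra
&=\la z,P_nz\ra+n(n-1)\la z,P_{n-2}z\ra-\sum_{i,j}\la x_jz_i,P_n(x_iz_j)\ra,\\
\la z^\top,P_nz^\top\ra
&=\la z,P_nz\ra-2\sum_i\la x_iz_0,P_nz_i\ra+\la z_0,P_nz_0\ra+n(n-1)\la z_0,P_{n-2}z_0\ra .
\end{align*}
Subtracting and using \eqref{eq:Bexp}, we obtain
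\begin{equation}\label{eq:wedge}
n(n-1)\cT_-(z)=\frac12\sum_{i,j}\la w_{ij},P_nw_{ij}\ra-\la z^\top,P_nz^\top\ra .
\end{equation}
In particular, $\cT_-(z)$ depends only on $z^\top$.

\medskip
\noindent\emph{Step 1: reduction by symmetry.}
The forms $\cE$ and $\cB$ are continuous on smooth fields and invariant under the action $z\mapsto Oz(O^{-1}\cdot)$ of $O(n+1)$. Let $\beta$ be tangent and divergence free, and average it over the stabilizer of a point $e\in\Sn$. The average is directed along the meridians through $e$, and its flux through each parallel is zero. Hence it vanishes. Since $\cH_\ell$ is spanned by zonal harmonics, $\beta$ is orthogonal to all the fields $hx$ and $\nabla h$ with respect to every continuous invariant bilinear form. Applied to the form $(z,z')\mapsto\la z^{(\ell)},z'\ra$, this also shows that
\begin{equation}\label{eq:tangent}
x\cdot\beta^{(\ell)}=0\qquad\text{for all }\ell .
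\end{equation}

An invariant bilinear form on $\cH_\ell\times\cH_{\ell'}$ is zero if $\ell\ne\ell'$, and it is a multiple of $\la\cdot,\cdot\ra$ if $\ell=\ell'$. It therefore suffices to treat the fields $z=z_0x+\nabla f$ with $z_0,f\in\cH_\ell$, and the fields $z=\beta$.

\medskip
\noindent\emph{Step 2: the fields $z_0x+\nabla f$.}
Let $\ell\ge1$ and $\mu\coloneqq\ell(\ell+n-1)$, and let $h\in\cH_\ell$ with $\|h\|=1$. From \eqref{eq:qr}, \eqref{eq:pm} and \eqref{eq:grad} we get
\begin{align*}
\cE(hx,hx)&=\frac{(\ell+n-1)q_{\ell+1}+\ell q_{\ell-1}}{2\ell+n-1}-q_\ell=(n-2)^2r_\ell,\\
\cE(hx,\nabla h)&=\frac{\mu\,(q_{\ell-1}-q_{\ell+1})}{2\ell+n-1}=-(n-2)\mu\,r_\ell,\\
\cE(\nabla h,\nabla h)&=\frac{\mu\,\bigl(\ell q_{\ell+1}+(\ell+n-1)q_{\ell-1}\bigr)}{2\ell+n-1}=\mu^2r_\ell .
\end{align*}
For $\ell=0$ we have $\nabla h=0$ and $\cE(hx,hx)=q_1-q_0=(n-2)^2r_0$. Since $\Delta f=-\mu f$ on $\cH_\ell$, in all cases
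\[
\cE(z_0x+\nabla f)=r_\ell\,\|(n-2)z_0+\Delta f\|^2 .
\]

For $z=\nabla h$, the functions $w_{ij}=x_i\partial_jh-x_j\partial_ih$ lie in $\cH_\ell$, and $\frac12\sum_{i,j}\|w_{ij}\|^2=\|\nabla h\|^2=\mu$. Hence \eqref{eq:wedge} gives
\[
n(n-1)\cT_-(\nabla h)=\mu p_\ell-\frac{\mu\,\bigl(\ell p_{\ell+1}+(\ell+n-1)p_{\ell-1}\bigr)}{2\ell+n-1}=0,
\]
because $\ell p_{\ell+1}=(\ell+n)p_\ell$ and $(\ell+n-1)p_{\ell-1}=(\ell-1)p_\ell$. Thus $\cT_-=0$ and $\cT_+=2\cE$ on the fields $z_0x+\nabla f$, as claimed.

\medskip
\noindent\emph{Step 3: the fields $\beta$.}
Clearly $\cE(\beta)=\la\beta,P_{n-2}\beta\ra$. By \eqref{eq:Bexp} and \eqref{eq:tangent},
\[
n(n-1)\cB(\beta^{(\ell)},\beta^{(\ell')})=\sum_{i,j}\bigl\la x_j\beta_i^{(\ell)},P_n(x_i\beta_j^{(\ell')})\bigr\ra,
\qquad
\sum_{i,j}\bigl\la x_j\beta_i^{(\ell)},x_i\beta_j^{(\ell')}\bigr\ra=0 .
\]
If $\ell\ne\ell'$, the two factors have at most one degree in common. The first sum is then a multiple of the second, so it vanishes.

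If $\ell=\ell'$, let $t_\pm$ be the contributions of the degrees $\ell\pm1$ to the second sum, so that $t_++t_-=0$. Extend $\beta^{(\ell)}$ as a homogeneous polynomial. Then \eqref{eq:tangent} holds on $\R^{n+1}$, and differentiation gives $\sum_ix_i\partial_j\beta_i^{(\ell)}=-\beta_j^{(\ell)}$. Therefore
\[
t_-=\frac1{2\ell+n-1}\sum_{i,j}\bigl\la\partial_j\beta_i^{(\ell)},x_i\beta_j^{(\ell)}\bigr\ra=-\frac{\|\beta^{(\ell)}\|^2}{2\ell+n-1}.
\]
By \eqref{eq:pdiff}, the first sum equals $p_{\ell+1}t_++p_{\ell-1}t_-=nq_\ell\|\beta^{(\ell)}\|^2$. We conclude that $\cB(\beta)=\frac1{n-1}\la\beta,P_{n-2}\beta\ra$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
If $m=0$, then $\Theta$ is constant. Let $m\ge1$ and omit the subscript $U$. We put
\[
R\coloneqq D^{-1},\qquad Z_i\coloneqq A_iR,\qquad Z_0\coloneqq\sum_ix_iZ_i=R-I .
\]
For $1\le a,b\le m$, the $(a,b)$ entries of $Z_1,\dots,Z_{n+1}$ form a field $Z^{ab}:\Sn\to\R^{n+1}$. Let
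\[
Z_{\rm sym}^{ab}\coloneqq\tfrac12(Z^{ab}+Z^{ba}),\qquad Z_{\rm skew}^{ab}\coloneqq\tfrac12(Z^{ab}-Z^{ba}).
\]

\medskip
\noindent\emph{Step 1: the inequality.}
Applying $\Lambda$ to \eqref{eq:kernel} and using Lemma~\ref{lem:comm}, we get
\begin{equation}\label{eq:lower}
\la\Theta,P_n\Theta\ra=n(n-1)\la\Phi,P_{n-2}\Phi\ra .
\end{equation}
Let $X\coloneqq(I-U^TU)^{1/2}R$. Since $\Phi=cR$ and $P_{n-2}1=(n-2)!$, we obtain from \eqref{eq:contraction} that
\begin{equation}\label{eq:first}
\begin{aligned}
\la\Phi,P_{n-2}\Phi\ra+\la X,P_{n-2}X\ra
&=\la R,P_{n-2}R\ra-\sum_i\la Z_i,P_{n-2}Z_i\ra\\
&=m\,(n-2)!\,|\Sn|+2\,(n-2)!\int_{\Sn}\tr Z_0\,dv-\sum_{a,b}\cE(Z^{ab}).
\end{aligned}
\end{equation}

We now turn the linear term into a quadratic one. The matrices
\[
D(y)R(x)=I+\sum_i(x_i-y_i)Z_i(x)
\qquad\text{and}\qquad
D(x)R(y)=I+\sum_i(y_i-x_i)Z_i(y)
\]
are inverse to each other. Taking the trace of their product gives
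\[
\sum_{a,b}\bigl((x-y)\cdot Z^{ab}(x)\bigr)\bigl((y-x)\cdot Z^{ba}(y)\bigr)
=\sum_i(y_i-x_i)\tr Z_i(x)+\sum_i(x_i-y_i)\tr Z_i(y).
\]
We apply $\Lambda$ and use $P_n1=0$ and $P_nx_i=n!\,x_i$. The result is
\[
\sum_{a,b}\cB(Z^{ab},Z^{ba})=2\,(n-2)!\int_{\Sn}\tr Z_0\,dv .
\]
The left side equals $\sum_{a,b}\bigl(\cB(Z^{ab}_{\rm sym})-\cB(Z^{ab}_{\rm skew})\bigr)$, while $\sum_{a,b}\cE(Z^{ab})=\sum_{a,b}\bigl(\cE(Z^{ab}_{\rm sym})+\cE(Z^{ab}_{\rm skew})\bigr)$. Inserting this into \eqref{eq:first} and recalling \eqref{eq:lower}, we arrive at the identity
\begin{equation}\label{eq:deficit}
\frac{m\,n!\,|\Sn|-\la\Theta,P_n\Theta\ra}{n(n-1)}
=\la X,P_{n-2}X\ra+\sum_{a,b}\cT_-(Z^{ab}_{\rm sym})+\sum_{a,b}\cT_+(Z^{ab}_{\rm skew}).
\end{equation}
All terms on the right are nonnegative by Lemma~\ref{lem:squares}. This proves the inequality.

\medskip
\noindent\emph{Step 2: in the case of equality the $A_i$ commute.}
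Suppose that the right side of \eqref{eq:deficit} vanishes. Then $X=0$, that is,
\begin{equation}\label{eq:isometry}
c^Tc=I-\sum_iA_i^TA_i .
\end{equation}
The tangential part of $Z$ corresponds to the matrix-valued one-form $\omega\coloneqq-dD\,R$. On the sphere, $\nabla^2D=(I-D)\gS$ and $dR=R\,\omega$. Hence, for tangent vectors $e$ and $e'$,
\begin{equation}\label{eq:domega}
(\nabla_e\omega)(e')=-(e\cdot e')\,Z_0+\omega(e')\,\omega(e),
\qquad
d\omega(e,e')=[\omega(e'),\omega(e)] .
\end{equation}

If $n\ge3$, Lemma~\ref{lem:squares} shows that $\beta(Z^{ab})=0$ for all $a,b$, so $d\omega=0$. If $n=2$, then \eqref{eq:Tplus} shows that $Z^{ab}_{\rm skew}$ has no tangential part, so $\omega$ takes values in the symmetric matrices. In that case $d\omega$ is symmetric, and it is also skew-symmetric by \eqref{eq:domega}. Again $d\omega=0$.

Thus $[\omega(e),\omega(e')]=0$ identically. We differentiate this relation covariantly in the direction $e$, where $e,e'$ are orthonormal. By \eqref{eq:domega} we get $[Z_0,\omega(e')]=0$. Consequently, at each point the matrices $Z_i$ commute with each other, and so with $R=I+Z_0$. Hence the matrices $A_i=Z_iR^{-1}$ commute.

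\medskip
\noindent\emph{Step 3: conclusion.}
Let $S\coloneqq I-\sum_iA_i^2$. We claim that $S$ is invertible. Otherwise its complexified kernel contains a common eigenvector $v$ of the $A_i$, with eigenvalues $\alpha_i$ satisfying $\sum_i\alpha_i^2=1$. By \eqref{eq:contraction} we also have $\sum_i|\alpha_i|^2\le1$. Thus $\alpha$ is a real unit vector and $D(\alpha)v=0$, which contradicts the regularity of $U$.

Let $e_1,\dots,e_n$ be an orthonormal tangent frame. Applying $\varphi$ entry by entry and using \eqref{eq:domega}, we find
\[
\varphi(Z)=(n-2)Z_0+\operatorname{div}\omega=-2Z_0+\sum_{s=1}^n\omega(e_s)^2=I-R^2+\sum_iZ_i^2=I-SR^2 .
\]
This matrix is symmetric by \eqref{eq:Tplus}. Hence $S^{-1}D(x)^2$ is symmetric for every $x\in\Sn$. Its mean over the sphere is $\bigl((n+2)S^{-1}-I\bigr)/(n+1)$, so $S$ is symmetric. Its odd part in $x$ is $-2\sum_ix_iS^{-1}A_i$, so each $S^{-1}A_i$ is symmetric. Therefore $A_i$ is a product of two commuting symmetric matrices, and it is symmetric.

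Now \eqref{eq:isometry} reads $c^Tc=S$. The left side has rank at most one and the right side is invertible, so $m=1$. Thus $A$ is a vector in $\R^{n+1}$ with $|A|<1$, and
\[
\Phi(x)=\pm\frac{\sqrt{1-|A|^2}}{1-A\cdot x}.
\]
Up to sign, this is the conformal factor of a M\"obius transformation $\Psi$, which satisfies $|\Psi(x)-\Psi(y)|^2=\Phi(x)\Phi(y)|x-y|^2$. Comparison with \eqref{eq:kernel} finishes the proof.
\end{proof}

\section{Proof of the eigenvalue bounds}\label{sec:proofs}

We now combine the results of the last two sections.

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
\emph{Step 1: the inequality.}
Let $g=e^{2w}\gS$, and let $u_0,\dots,u_{k-1}$ be orthonormal eigenfunctions of $P_n^g$ for $\lambda_0,\dots,\lambda_{k-1}$. We apply Theorem~\ref{thm:maps} to the measures $u_j\,dv_g$. Every component of the resulting map $\Theta$ is orthogonal to $u_0,\dots,u_{k-1}$ in $L^2(dv_g)$. The variational principle and Theorem~\ref{thm:energy} give
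\begin{equation}\label{eq:chain}
\lambda_k(P_n^g)\vol(g)=\lambda_k(P_n^g)\int_{\Sn}|\Theta|^2\,dv_g\le\la\Theta,P_n\Theta\ra\le m\,n!\,|\Sn|\le k\,n!\,|\Sn| .
\end{equation}

\medskip
\noindent\emph{Step 2: the case of equality.}
If equality holds throughout \eqref{eq:chain}, then $m=k$, and Theorem~\ref{thm:energy} gives $k=1$. It also shows that the components of $\Theta$ span the same space as those of a M\"obius transformation $\Psi$. Equality in the variational principle implies
\[
P_n\Psi=\lambda_1(P_n^g)\,e^{nw}\,\Psi .
\]
On the other hand, conformal covariance gives $P_n\Psi=n!\,J_\Psi\Psi$, where $J_\Psi$ is the volume density of $\Psi^*\gS$. Hence $e^{nw}$ is a constant multiple of $J_\Psi$, and $g=c\,\Psi^*\gS$. Conversely, these metrics give equality for $k=1$, since $p_1=n!$.

\medskip
\noindent\emph{Step 3: optimality of the constant.}
As in dimension two \cite{CE}, we use $k$ separating bubbles. Fix distinct points $y_1,\dots,y_k\in\R^n$ and $\varepsilon>0$. Let $\Psi_a$ be the M\"obius transformation given in stereographic coordinates by $y\mapsto(y-y_a)/\varepsilon$. Let $g_\varepsilon$ be the conformal metric with volume density $\sum_{a=1}^kJ_{\Psi_a}$, so that $\vol(g_\varepsilon)=k|\Sn|$.

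Let $\mathfrak H$ be the Hilbert space $H^{n/2}(\Sn)/\R$ with norm $\la u,P_nu\ra^{1/2}$. The operator $T:\mathfrak H\to L^2(\Sn)$ that subtracts the mean is compact, and $\|T\|^2=1/n!$. The operators $C_au\coloneqq u\circ\Psi_a^{-1}$ are unitary on $\mathfrak H$. If $u$ satisfies the $k$ linear conditions $\int_{\Sn}u\circ\Psi_a^{-1}\,dv=0$, then
\[
\int_{\Sn}u^2\,dv_{g_\varepsilon}=\sum_{a=1}^k\|TC_au\|^2\le\bigl\|(TC_aC_b^{-1}T^*)_{a,b=1}^k\bigr\|\,\la u,P_nu\ra .
\]

For $a\ne b$, the operator $C_aC_b^{-1}$ is composition with the translation by $(y_a-y_b)/\varepsilon$. For smooth $u$ and $v$, dominated convergence gives
\[
\la C_aC_b^{-1}u,P_nv\ra\longrightarrow u(\infty)\int_{\Sn}P_nv\,dv=0\qquad\text{as }\varepsilon\to0 .
\]
Thus $C_aC_b^{-1}\to0$ weakly. Since $T$ is compact, $TC_aC_b^{-1}T^*\to0$ in norm. The norm of the above operator matrix therefore tends to $1/n!$. By the max-min principle, $\liminf_{\varepsilon\to0}\lambda_k(P_n^{g_\varepsilon})\ge n!$.
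\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Let $\widetilde V\,dv$ be the image of the measure $V\,dy$ under stereographic projection, and put
\[
\mathfrak q(u,v)\coloneqq\la u,P_nv\ra-\int_{\Sn}\widetilde Vuv\,dv,\qquad u,v\in C^\infty(\Sn).
\]
We first check that the negative index of $\mathfrak q$ is $N(V)$. By definition, $N(V)$ is its index on the functions that vanish near the pole. Take $\chi\in C_c^\infty(\R^n)$ with $0\le\chi\le1$ and $\chi=1$ near the origin. As functions on the sphere, the dilates $\chi(\cdot/j)$ are bounded in $H^{n/2}$ and tend to $1$ away from the pole, hence also weakly in $H^{n/2}$. By Mazur's lemma, suitable convex combinations $\chi_j$ tend to $1$ both in $H^{n/2}$ and pointwise away from the pole. Then $\mathfrak q(\chi_ju,\chi_jv)\to\mathfrak q(u,v)$ for all smooth $u,v$. So a finite-dimensional negative definite subspace stays negative definite after multiplication by $\chi_j$ with large $j$, and the two indices agree.

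We may assume that $k\coloneqq N(V)$ is finite. If $k=0$, the assertion is the inequality $\mathfrak q(1,1)\ge0$. Otherwise let $u_1,\dots,u_k$ span a maximal negative definite subspace. Then $\mathfrak q$ is nonnegative on its $\mathfrak q$-orthogonal complement. We apply Theorem~\ref{thm:maps} to the measures $(P_nu_j-\widetilde Vu_j)\,dv$. All components of $\Theta$ lie in this complement, so Theorem~\ref{thm:energy} gives
\[
\int_{\R^n}V\,dy=\int_{\Sn}\widetilde V\,|\Theta|^2\,dv\le\la\Theta,P_n\Theta\ra\le k\,n!\,|\Sn| .
\]

Finally, choose $\widetilde V\,dv=\lambda_k(P_n^{g_\varepsilon})\,dv_{g_\varepsilon}$ with $g_\varepsilon$ as in the previous proof. Then $N(V)\le k$, and $\int_{\R^n}V\,dy$ tends to $k\,n!\,|\Sn|$ as $\varepsilon\to0$.
\end{proof}

\section{An alternative argument in dimension two}\label{sec:two}

On a surface the correction term is local: it is the Laplacian of $\log|\det D|$. This gives a proof of the energy estimate that does not use spherical harmonics and applies to every immersed surface.

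\begin{proof}[Proof of Theorem~\ref{thm:willmore}]
Let $u_0,\dots,u_{k-1}$ be the first $k$ eigenfunctions of $-\Delta_g$. The fibres of $\iota$ are finite, so the measures $\iota_*(u_j\,dv_g)$ have no atoms. Let $\Theta$ and $U\in\cK_m$ be given by Theorem~\ref{thm:maps}. Orthogonality to the constant $u_0$ shows that $\Theta$ is not constant, so $m\ge1$. We write $D=D_U$, $\Phi=\Phi_U$ and $R=D^{-1}$, and we regard all these as functions on $M$. Gradients, Laplacians and the measure $dv$ now refer to the metric $\iota^*\gS$.

By \eqref{eq:kernel},
\[
|\Theta(x)-\Theta(y)|^2=|x-y|^2\,\Phi(x)\cdot\Phi(y),
\]
so $|\nabla\Theta|^2=2|\Phi|^2$ on $M$. The variational principle and the conformal invariance of the Dirichlet integral yield
\begin{equation}\label{eq:surface}
\lambda_k(-\Delta_g)\vol(g)\le2\int_M|\Phi|^2\,dv .
\end{equation}

For $e\in\R^{n+1}$ put $Z(e)\coloneqq\sum_ie_iA_iR$. At a point of $M$ with image $x$, choose an orthonormal basis of $\R^{n+1}$ that consists of $x$, tangent vectors $\tau_1,\tau_2$, and normal vectors $\eta_1,\dots,\eta_{n-2}$. Since $R=I+Z(x)$, inequality \eqref{eq:contraction} gives
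\[
|\Phi|^2\le|R|^2-\sum_i|A_iR|^2=m+2\tr Z(x)-\sum_s|Z(\tau_s)|^2-\sum_t|Z(\eta_t)|^2 .
\]
The immersion satisfies $\Delta x=-2x+2H$. Therefore
\begin{align*}
\Delta\log|\det D|&=\tr\bigl((\Delta D)R\bigr)-\sum_s\tr\bigl((\partial_{\tau_s}D)R\,(\partial_{\tau_s}D)R\bigr)\\
&=2\tr Z(x)-2\tr Z(H)-\sum_s\tr\bigl(Z(\tau_s)^2\bigr).
\end{align*}
We subtract this identity from the preceding inequality and complete the squares:
\[
|\Phi|^2-\Delta\log|\det D|
\le m\,(1+|H|^2)-\frac12\sum_s\bigl|Z(\tau_s)-Z(\tau_s)^T\bigr|^2-\sum_t\bigl|Z(\eta_t)-(H\cdot\eta_t)I\bigr|^2 .
\]
Since $U$ is regular, $\log|\det D|$ is smooth on $M$. Integration gives $\int_M|\Phi|^2\,dv\le m\,\mathcal W(\iota)\le k\,\mathcal W(\iota)$, and the theorem follows from \eqref{eq:surface}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} J.~Agler and J.~E.~McCarthy, \emph{Pick interpolation and Hilbert function spaces}, Grad. Stud. Math., vol.~44, Amer. Math. Soc., 2002.

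\bibitem{BTV} J.~A.~Ball, T.~T.~Trent, and V.~Vinnikov, \emph{Interpolation and commutant lifting for multipliers on reproducing kernel Hilbert spaces}, Oper. Theory Adv. Appl. \textbf{122} (2001), 89--138.

\bibitem{Bec} W.~Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. (2) \textbf{138} (1993), 213--242.

\bibitem{Bra} T.~P.~Branson, \emph{Sharp inequalities, the functional determinant, and the complementary series}, Trans. Amer. Math. Soc. \textbf{347} (1995), 3671--3742.

\bibitem{Case} J.~S.~Case, \emph{The Frank--Lieb approach to sharp Sobolev inequalities}, Commun. Contemp. Math. \textbf{23} (2021), 2050015.

\bibitem{CE} B.~Colbois and A.~El~Soufi, \emph{Extremal eigenvalues of the Laplacian in a conformal class of metrics: the `conformal spectrum'}, Ann. Global Anal. Geom. \textbf{24} (2003), 337--349.

\bibitem{EG} M.~Eddaoudi and A.~Girouard, \emph{Upper bounds for the second nonzero eigenvalue of the Laplacian via folding and conformal volume}, preprint, 2025.

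\bibitem{Ej} N.~Ejiri, \emph{The boundary of the space of full harmonic maps of $S^2$ into $S^{2m}(1)$ and extra eigenfunctions}, Japan. J. Math. \textbf{24} (1998), 83--121.

\bibitem{FM} S.~D.~Fisher and C.~A.~Micchelli, \emph{The $n$-width of sets of analytic functions}, Duke Math. J. \textbf{47} (1980), 789--801.

\bibitem{FGWW} R.~L.~Frank, Y.~Ge, G.~Wang, and W.~Wei, \emph{A new sharp Sobolev inequality between the $Q$-curvature and the scalar curvature on Euclidean space}, arXiv:2610.39659, 2026.

\bibitem{GJMS} C.~R.~Graham, R.~Jenne, L.~J.~Mason, and G.~A.~J.~Sparling, \emph{Conformally invariant powers of the Laplacian. I. Existence}, J. London Math. Soc. (2) \textbf{46} (1992), 557--565.

\bibitem{GNS} A.~Grigor'yan, N.~Nadirashvili, and Y.~Sire, \emph{A lower bound for the number of negative eigenvalues of Schr\"odinger operators}, J. Differential Geom. \textbf{102} (2016), 395--408.

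\bibitem{GNY} A.~Grigor'yan, Y.~Netrusov, and S.-T.~Yau, \emph{Eigenvalues of elliptic operators and geometric applications}, Surv. Differ. Geom. \textbf{9} (2004), 147--217.

\bibitem{HS} P.~Hartman and G.~Stampacchia, \emph{On some non-linear elliptic differential-functional equations}, Acta Math. \textbf{115} (1966), 271--310.

\bibitem{Her} J.~Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{270} (1970), A1645--A1648.

\bibitem{HPP} E.~Humbert, R.~Petrides, and B.~Premoselli, \emph{Extremising eigenvalues of the GJMS operators in a fixed conformal class}, arXiv:2505.08280, 2025.

\bibitem{KNPP} M.~Karpukhin, N.~Nadirashvili, A.~V.~Penskoi, and I.~Polterovich, \emph{An isoperimetric inequality for Laplace eigenvalues on the sphere}, J. Differential Geom. \textbf{118} (2021), 313--333.

\bibitem{Kim} H.~N.~Kim, \emph{Extremal metrics of GJMS operators in critical dimensions}, arXiv:2611.40137, 2026.

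\bibitem{Kok} G.~Kokarev, \emph{Conformal volume and eigenvalue problems}, Indiana Univ. Math. J. \textbf{69} (2020), 1975--2003.

\bibitem{Kor} N.~Korevaar, \emph{Upper bounds for eigenvalues of conformal metrics}, J. Differential Geom. \textbf{37} (1993), 73--93.

\bibitem{LY} P.~Li and S.-T.~Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982), 269--291.

\bibitem{Nad} N.~Nadirashvili, \emph{Isoperimetric inequality for the second eigenvalue of a sphere}, J. Differential Geom. \textbf{61} (2002), 335--340.

\bibitem{NS} N.~Nadirashvili and Y.~Sire, \emph{Isoperimetric inequality for the third eigenvalue of the Laplace--Beltrami operator on $\mathbb S^2$}, J. Differential Geom. \textbf{107} (2017), 561--571.

\bibitem{PA} S.~P\'erez-Ayala, \emph{Extremal metrics for the Paneitz operator on closed four-manifolds}, J. Geom. Phys. \textbf{182} (2022), 104666.

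\bibitem{Pet} R.~Petrides, \emph{Maximization of the second conformal eigenvalue of spheres}, Proc. Amer. Math. Soc. \textbf{142} (2014), 2385--2394.

\end{thebibliography}

\end{document}
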